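\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{example}[dfn]{Example}
\newtheorem{remark}[dfn]{Remark}
\newtheorem{notation}[dfn]{Notation}
\theoremstyle{plain}
\newtheorem{theorem}[dfn]{Theorem}
\newtheorem{lemma}[dfn]{Lemma}
\newtheorem{proposition}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{question}[dfn]{Question}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\CO{{\mathcal O}}
\def\CPinf{{\mathbb C}{\mathbb P}^{\infty}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Affine bundles and homotopy types of complex singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every finite connected complex $K$ and every $n\ge 2$, the link of some $(n+1)$-dimensional isolated complex singularity admits an $n$-connected map to $K\times\CPinf$, and so does some $n$-dimensional irreducible projective variety. We also show that the cohomology ring and the Pontryagin classes do not determine a simply connected link up to finitely many possibilities, which answers a question of Koll\'ar.
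\end{abstract}

\maketitle

\section{Introduction}

Hodge theory severely limits the homotopy type of a smooth complex-projective variety. Its fundamental group is special \cite{ABC}. If it is simply connected, then it is formal \cite{DGMS} and, in dimension at least $3$, its integral cohomology ring and Pontryagin classes determine it up to finitely many diffeomorphism types \cite{Sullivan}.

The restrictions on the fundamental group disappear in the presence of singularities. Answering a question of Toledo, Simpson \cite[Theorem 12.1]{Simpson} realized all finitely-presented groups by irreducible projective varieties. Kapovich \cite{Kapovich} did so by irreducible surfaces with only normal crossings and Whitney umbrellas. Kapovich and Koll\'ar \cite{KK} realized all these groups by links of $3$-dimensional isolated singularities.

Much less is known about the rest of the homotopy type. The {\em dual complex} of a normal singularity can have any finite connected homotopy type \cite{Links}, but that result controls only the fundamental group of the link itself. Koll\'ar points out in \cite{Links} that simply connected links might still resemble smooth projective varieties. This leads to

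\begin{question}\label{ques:main}
Are there restrictions on the higher homotopy, below the middle dimension, of links of isolated singularities or of irreducible projective varieties?
\end{question}

A map is {\em $n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$. Our main result is

\begin{theorem}\label{thm:main}
Let $K$ be a finite connected cell complex and let $n\ge 2$. Then:

1. There exists a normal isolated complex singularity of dimension $n+1$ whose link $L$ admits an $n$-connected map $L\to K\times \CPinf$. One can take $L$ to be stably parallelizable.

2. There exists an irreducible complex-projective variety $X$ of dimension $n$ which admits an $n$-connected map $X\to K\times\CPinf$.
\end{theorem}

Thus, apart from one copy of $\Z$ in $\pi_2$, the homotopy groups below the middle dimension, the action of $\pi_1$ on them and the Postnikov invariants are those of an arbitrary finite complex. For $n=2$ we recover the theorem of Kapovich and Koll\'ar on links and the theorem of Simpson. Maps from $n$-dimensional complexes lift, up to homotopy, through $n$-connected maps. We therefore get

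\begin{cor}\label{cor:retract}
For $n\ge 2$, every finite connected complex of dimension $\le n$ is a homotopy retract of the link of an $(n+1)$-dimensional isolated singularity, and of an $n$-dimensional irreducible projective variety.
\end{cor}

For links, the range in both statements is sharp. By a theorem of Durfee and Hain \cite{DH}, on the link of an $(n+1)$-dimensional isolated singularity the product of two rational cohomology classes of degrees $\le n$ vanishes as soon as its degree is $\ge n+1$. Hence, the torus $T^{n+1}$ is not a retract of such a link.

Koll\'ar \cite[Question 67]{Links} asked how far the integral cohomology ring and characteristic classes determine the diffeomorphism type of a simply connected link. The analogue of Sullivan's finiteness theorem fails, even for homotopy types:

\begin{theorem}\label{thm:infinite}
For every sufficiently large $n$ there exist infinitely many normal $n$-dimensional isolated singularities whose links are simply connected and stably parallelizable, have isomorphic integral cohomology rings, and have pairwise non-isomorphic groups $\pi_4$.
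\end{theorem}

In particular, all Pontryagin and Stiefel--Whitney classes of these links vanish. Both results on links rest on the fact that every projective variety, however singular, is the exceptional set of a small resolution:

\begin{theorem}\label{thm:contract}
Let $Z\subset \P^N$, $N\ge 2$, be a nonempty connected closed algebraic subset, and let $n\ge 2N$. Then there exist a smooth $n$-dimensional variety $Y\supset Z$, a normal affine variety $X$ with a point $0$, and a projective morphism $f: Y\to X$ so that:

1. $f^{-1}(0)=Z$ and $f: Y\setminus Z\to X\setminus\{0\}$ is an isomorphism.

2. The link $L$ of $(X,0)$ is stably parallelizable and admits a $(2k-1)$-connected map to $Z$, where $k=n-\dim Z$.
\end{theorem}

\begin{remark}
The factor $\CPinf$ cannot be dropped from Part 2 of Theorem \ref{thm:main}, because of the hyperplane class. We do not know whether it can be dropped from Part 1. For this reason we do not settle Koll\'ar's question whether the Betti numbers of links are arbitrary \cite[Question 65]{Links}. Also, unlike \cite{Kapovich}, Part 2 gives no control over the singularities of $X$.
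\end{remark}

The method of \cite{Examples, KK, Links} realizes a given variety $Z$ as an exceptional {\em divisor}. This requires $Z$ to have mild singularities, and the link is hard to compare with $Z$. Here we make the codimension of $Z$ large instead. We perturb the equations of $Z$, as in \cite{Examples}, but we use many new variables, which enter linearly. Equations of this form are known in commutative algebra as forcing equations \cite{Hochster}. Their solution set $Y$ is a bundle of affine spaces over $\P^N$, so it is smooth whatever $Z$ is, and the link is compared with $Z$ by general position.

Since $Z$ is now allowed to be very singular, we can take it to be a union of linear subspaces indexed by the simplices of $K$. These unions are described in \S\ref{sec:complexes}. They replace the complexes of blown-up projective spaces of \cite{KK, Kapovich}. We prove Theorem \ref{thm:contract} in \S\ref{sec:bundles} and Theorem \ref{thm:infinite} in \S\ref{sec:examples}. Theorem \ref{thm:main} is proven in \S\ref{sec:constructing}, where irreducibility is achieved by gluing a variety to itself, following the idea of \cite{Simpson}.

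\section{Preliminaries}\label{sec:prelim}

\begin{notation}
Varieties are reduced, defined over $\C$, and carry the classical topology. Cohomology has integer coefficients. We identify a simplicial complex with its geometric realization.
\end{notation}

\medskip
{\bf Connectivity of maps.} A map is $n$-connected if and only if all its homotopy fibers are $(n-1)$-connected. Compositions of $n$-connected maps are $n$-connected. An $n$-connected map induces isomorphisms on homology and cohomology in degrees $<n$.

The next lemma is \cite[Theorem 6.7.9]{tomDieck}, applied to double mapping cylinders.

\begin{lemma}\label{lem:gluing}
Consider a morphism $(f_1,f_0,f_2)$ of diagrams
$$
(A_1\leftarrow A_0\to A_2)\longrightarrow (B_1\leftarrow B_0\to B_2),
$$
where $A_0\to A_1$ and $B_0\to B_1$ are closed cofibrations. If $f_0,f_1,f_2$ are $n$-connected, then so is the map of push-outs $A_1\cup_{A_0}A_2\to B_1\cup_{B_0}B_2$.
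\end{lemma}

In our applications, $A_0\to A_1$ and $B_0\to B_1$ are inclusions of compact semialgebraic sets. They are cofibrations, since such pairs can be triangulated.

\begin{lemma}\label{lem:circle}
1. Suppose that $f: A\to B$ is covered by a morphism $\tilde f$ of principal circle bundles. Then $f$ is $n$-connected if and only if $\tilde f$ is.

2. Let $S\to A$ be a principal circle bundle with classifying map $\kappa: A\to\CPinf$, and let $\mu: A\to K$ be a map. If the composition $S\to A\to K$ is $n$-connected, then so is $(\mu,\kappa): A\to K\times\CPinf$.
\end{lemma}
\begin{proof}
The map $\tilde f$ is the pull-back of $f$ along a surjective fibration, so the two maps have the same homotopy fibers. For Part 2, apply this to the bundle $K\times S^\infty\to K\times \CPinf$ and use contractibility of $S^\infty$.
\end{proof}

\medskip
{\bf Links.} Let $X\subset\C^M$ be a variety of pure dimension $m$ which contains $0$ and is smooth away from $0$. The {\em link} of $(X,0)$ is the intersection $L$ of $X$ with a small sphere centered at $0$. It is a closed oriented $(2m-1)$-manifold, independent of the embedding. If $L$ is connected, then the normalization of $X$ is homeomorphic to $X$ and has the same link.

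Suppose that $f: Y\to X$ is a proper morphism from a smooth variety, which is an isomorphism over $X\setminus\{0\}$. Set $Z:=f^{-1}(0)$ and $T:=\{|f|\le\epsilon\}$. For small $\epsilon>0$, the set $T$ is a compact manifold with boundary $L$, and the inclusions
\begin{equation}\label{eq:nbd}
Z\subset T,\qquad L\subset T\setminus Z
\end{equation}
are homotopy equivalences, see \cite{Durfee}.

\medskip
{\bf Lefschetz theorems.} We will need the following two statements, see \cite[Part II, \S\S 1.2, 1.3]{GM}.

\begin{theorem}\label{thm:lefschetz}
1. If $A\subset\P^M$ is the common zero set of $M-n$ forms of the same degree, then the inclusion $A\subset\P^M$ is $n$-connected.

2. Let $(X,0)$ be an isolated singularity of pure dimension $m\ge 3$, with link $L$, and let $H$ be a generic hyperplane through $0$. Then $(X\cap H,0)$ is an isolated singularity of dimension $m-1$, and the inclusion $L\cap H\subset L$ is $(m-2)$-connected.
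\end{theorem}

In Part 1 the set $A$ is allowed to be singular.

\section{Complexes of projective spaces}\label{sec:complexes}

Let $K$ be a finite simplicial complex with vertex set $I$. Fix $c\ge 1$ and set $V:=\C^c$. For $x=(x_i)_{i\in I}\in V^I$ let $\supp(x):=\{i: x_i\ne 0\}$. Define
$$
S_c(K):=\{x\in V^I:\ |x|=1,\ \supp(x) \hbox{ is a simplex of } K\}
$$
and
$$
Z_c(K):=S_c(K)/S^1\subset\P(V^I).
$$
Thus $Z_c(K)$ is the union of the linear subspaces $\P(V^\sigma)$, where $\sigma$ runs over the simplices of $K$. For $c=1$ it is the Stanley--Reisner variety of $K$. Regarding the numbers $|x_i|^2$ as barycentric coordinates, we obtain an $S^1$-invariant map
$$
\mu: S_c(K)\to K .
$$
We use the same letter for the induced map $Z_c(K)\to K$, and we let $\kappa: Z_c(K)\to \CPinf$ be the inclusion.

The following is an elementary instance of the description of subspace arrangements by homotopy colimits, cf.\ \cite{ZZ}.

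\begin{proposition}\label{prop:model}
The maps $\mu: S_c(K)\to K$ and $(\mu,\kappa): Z_c(K)\to K\times\CPinf$ are $(2c-1)$-connected.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:circle}, it suffices to consider the first map. We use induction on the number of simplices, the empty complex being trivial. If $K$ is a closed simplex, then $K$ is contractible and $S_c(K)$ is a sphere of dimension $\ge 2c-1$, so the claim holds.

Otherwise, let $\sigma$ be a maximal closed simplex of $K$, and let $K'$ be obtained from $K$ by removing the interior of $\sigma$. Then
$$
K=K'\cup_{\partial\sigma}\sigma,\qquad S_c(K)=S_c(K')\cup_{S_c(\partial\sigma)}S_c(\sigma).
$$
Each of $K',\sigma,\partial\sigma$ has fewer simplices than $K$. We conclude by Lemma \ref{lem:gluing}.
\end{proof}

\section{Affine bundles and small resolutions}\label{sec:bundles}

In this section we prove Theorem \ref{thm:contract}. Suppose that we are given the following data on $\P^N$:

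\begin{enumerate}
\item An algebraic vector bundle $E$ and a section $s$ of $E$, whose zero set $Z$ is nonempty and connected.

\item A bundle $F=\CO(a_1)\oplus\dots\oplus\CO(a_r)$, where all $a_l>0$.

\item A surjective bundle map $h: F^*\to E$.
\end{enumerate}

Let $\pi: F^*\to\P^N$ be the projection from the total space, and set
$$
Y:=\{t\in F^*:\ h(t)=s(\pi(t))\},\qquad n:=N+\rk F-\rk E .
$$
The intersection of $Y$ with the zero section of $F^*$ is the zero set of $s$. We identify it with $Z$.

\begin{example}
Suppose that $Z$ is defined by forms $s_j(y_0,\dots,y_N)$ of degree $d$. One can take $Y$ to be given by the equations
$$
s_j(y)=\sum_{i=0}^N t_{ji}\,y_i^{d+1},
$$
where each $t_{ji}$ is the fiber coordinate on a copy of $\CO(-1)$. On the chart $y_i\ne 0$ these equations can be solved for the variables $t_{ji}$.
\end{example}

\begin{proposition}\label{prop:contract}
Assume that $k:=n-\dim Z\ge 1$. Then:

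1. $Y$ is a smooth irreducible variety of dimension $n$, and there is an isomorphism of topological vector bundles
\begin{equation}\label{eq:tangent}
TY\oplus\pi^*E\cong \pi^*(T\P^N\oplus F^*).
\end{equation}

2. There is a projective morphism $f$ from $Y$ to a normal affine variety $X$, and a point $0\in X$, so that $f^{-1}(0)=Z$ and $f: Y\setminus Z\to X\setminus\{0\}$ is an isomorphism.

3. The link of $(X,0)$ admits a $(2k-1)$-connected map to $Z$.
\end{proposition}
\begin{proof}
Since $h$ is surjective, $s$ lifts to a section of $F^*$ over every affine open subset of $\P^N$. Over such a subset, $Y$ is a translate of the vector bundle $\ker h$. Hence, $Y$ is smooth and irreducible of dimension $n$, and its vertical tangent bundle is $\pi^*\ker h$. This proves Part 1.

For $a>0$, the bundle $\CO(-a)$ is the subbundle of the trivial bundle with fiber $\operatorname{Sym}^a\C^{N+1}$, whose fiber over $[y]$ is spanned by $y^a$. Therefore, $F^*$ is a closed subvariety of some $\P^N\times\C^M$. The projection $f_0: F^*\to\C^M$ is projective, and $f_0^{-1}(0)$ is the zero section. Since the Veronese map is an embedding, the point $[y]$ is a regular function of any nonzero multiple of $y^a$. Thus, away from the zero section, $f_0$ is an isomorphism onto its image. It follows that $X_0:=f_0(Y)$ is a closed subvariety of $\C^M$, that the preimage of $0$ in $Y$ is $Z$, and that $Y\setminus Z\cong X_0\setminus\{0\}$.

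Let $L$ be the link of $(X_0,0)$ and let $T\subset Y$ be as in \eqref{eq:nbd}. The set $Z$ is a finite union of smooth submanifolds of real codimension $\ge 2k$ in $Y$. By transversality, the inclusion $T\setminus Z\subset T$ is $(2k-1)$-connected. In view of \eqref{eq:nbd}, we obtain a $(2k-1)$-connected map $L\to Z$.

In particular, $L$ is connected. Hence, the normalization $X$ of $X_0$ has a single point over $0$, and its link is again $L$. Since $Y$ is smooth, $f_0$ lifts to the required morphism $f: Y\to X$.
\end{proof}

\medskip
{\em Proof of Theorem \ref{thm:contract}.} It remains to choose $E,s,F,h$ so that $Y$ has the given dimension $n$ and is stably parallelizable.

Choose $d\ge 1$ so that $Z$ is the common zero set of the forms of degree $2d$ which vanish on it. These forms have no base points on $\P^N\setminus Z$. Hence, $N+1$ generic ones, $s_0,\dots,s_N$, already have the common zero set $Z$. Define
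$$
F_0:=\bigoplus_{j \text{ odd}}\CO(jd)^{\oplus\binom{N+1}{j}},\qquad
E_0:=\bigoplus_{j>0 \text{ even}}\CO(jd)^{\oplus\binom{N+1}{j}} .
$$
In the topological $K$-theory of $\P^N$ we have $(1-[\CO(1)])^{N+1}=0$ and, hence, $(1-[\CO(d)])^{N+1}=0$. Expanding, we get
\begin{equation}\label{eq:K}
[F_0]=[E_0]+1 .
\end{equation}
Now set
$$
F:=F_0^{\oplus(n+1)},\qquad E:=E_0^{\oplus(n+1)}\oplus\CO(1)^{\oplus(N+1)} .
$$
Then $\rk F-\rk E=n-N$. The bundle $E$ has at least $N+1$ summands $\CO(2d)$. We let $s$ be the section with components $s_0,\dots,s_N$ in these summands, and with all other components zero.

The bundle $\operatorname{Hom}(F^*,E)$ is globally generated. In each of its fibers, the non-surjective maps form a subvariety of codimension $n-N+1>N$. Therefore, a generic global map $h: F^*\to E$ is surjective at every point, and Proposition \ref{prop:contract} applies.

Lastly, $[T\P^N]=(N+1)[\CO(1)]-1$. Together with \eqref{eq:K}, this gives
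$$
[T\P^N]+[F]-[E]=n .
$$
The bundles $F$ and $F^*$ are isomorphic as real vector bundles. By \eqref{eq:tangent}, the real bundle $TY$ is stably trivial. The link $L$ is a real hypersurface in $Y$ with trivial normal bundle, so it is stably parallelizable. \qed

\section{A family of examples}\label{sec:examples}

The goal of this section is to prove Theorem \ref{thm:infinite}. We first construct singular projective varieties with the corresponding properties.

\begin{proposition}\label{prop:family}
There exist $N$ and connected, simply connected, closed algebraic subsets $Z_m\subset\P^N$, $m=2,3,\dots$, so that:

1. The graded rings $H^*(Z_m)$ are all isomorphic.

2. The group $\pi_4(Z_m)$ contains an element of order $m$.
\end{proposition}

The number $m$ will be the multiplicity of a triple Whitehead product, which is invisible to cup products.

\medskip
{\bf Definition of $Z_m$.} Let $K$ be the simplicial mapping cylinder of a simplicial approximation to the Hopf map $\eta: S^3\to S^2$. Thus, $K$ is homotopy equivalent to $S^2$ and contains a subcomplex $K'\cong S^3$ whose inclusion represents $\eta$. Fix a vertex $v\in K'$. Set
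$$
W':=Z_3(K'),\qquad c:=\dim W'+1,\qquad W:=Z_c(K).
$$
The inclusion $\C^3\subset\C^c$ gives $W'\subset W$. We also set
$$
P:=Z_c(\{v\})\cong\P^{c-1},\qquad U:=W'\cup P\subset W .
$$
Note that $W'\cap P$ is a plane in $P$. Let $o:=[1:0]\in\P^1$ and
$$
Q:=(W\times\{o\})\cup(U\times\P^1)\subset W\times\P^1 .
$$
Let $g_m:\P^1\to\P^1$ be the map $[z_0:z_1]\mapsto[z_0^m:z_1^m]$.

Let $x_\alpha$ be the homogeneous coordinates on $W$. Define the morphism $\phi_m: W\times\P^1\to\P^N$ by the monomials
$$
x_\alpha z_0^m,\ \ x_\alpha z_1^m\quad\hbox{(all $\alpha$)},\qquad
x_\alpha z_0^{m-1}z_1\quad\hbox{(those $\alpha$ for which $x_\alpha|_P=0$)} .
$$
The number $N$ does not depend on $m$. The monomials of the first group give the Segre image of $(w,g_m(z))$. Those of the second group vanish if $w\in P$, and otherwise they determine $z$. Therefore, as a topological space,
$$
Z_m:=\phi_m(Q)
$$
is the push-out of the diagram
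\begin{equation}\label{eq:pushout}
Q\ \supset\ P\times\P^1\ \xrightarrow{\ id\times g_m\ }\ P\times\P^1 .
\end{equation}
In particular, $W=W\times\{o\}$ embeds in $Z_m$, and the projection to the first factor gives a retraction $r: Z_m\to W$.

\medskip
{\bf Cohomology of $Z_m$.} Let $a\in H^2(W)$ be the hyperplane class. Since $a$ generates the ring $H^*(P)$, the restriction $H^*(W)\to H^*(P)$ is surjective.

\begin{lemma}\label{lem:restriction}
If $\omega\in H^j(W)$ vanishes on $P$, then it vanishes on $U$.
\end{lemma}
\begin{proof}
The restriction $H^*(P)\to H^*(W'\cap P)$ is surjective. By the Mayer--Vietoris sequence, $H^*(U)$ injects into $H^*(W')\oplus H^*(P)$. Thus, we only need to show that $\omega$ vanishes on $W'$.

This is clear if $j>2\dim W'=2c-2$. If $j\le 2c-2$, then Proposition \ref{prop:model} gives $H^j(W)=H^j(K\times\CPinf)$. Hence,
$$
\omega=\omega_0+\mu^*(\xi)\,\omega_1,
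$$
where $\xi$ generates $H^2(K)$ and $\omega_0,\omega_1$ are polynomials in $a$. The map $\mu$ is constant on $P$, and $H^j(\CPinf)\to H^j(P)$ is injective. Therefore, $\omega_0=0$. Lastly, $\mu(W')\subset K'$ and $H^2(K')=0$, so $\mu^*(\xi)$ vanishes on $W'$.
\end{proof}

Let $R\subset H^*(U)$ be the image of $H^*(W)$, and let $J$ be the kernel of $H^*(U)\to H^*(P)$. By the lemma, $R$ restricts isomorphically to $H^*(P)$. Thus, $H^*(U)=J\oplus R$ as a module over $H^*(W)$.

The retraction $r$ splits $H^*(Z_m)$ as the sum of the subring $H^*(W)$ and the ideal $H^*(Z_m,W)$. Let $u$ generate $H^2(\P^1,o)$. By excision, $H^*(Q,W)=H^*(U)u$. The relative Mayer--Vietoris sequence of \eqref{eq:pushout} contains the map
$$
H^*(U)u\oplus H^*(P)u\to H^*(P)u,\qquad (\alpha u,\beta u)\mapsto(\alpha|_P-m\beta)u .
$$
This map is surjective, so $H^*(Z_m,W)$ is its kernel. This identification respects products and the action of $H^*(W)$. Since $u^2=0$, the ideal $H^*(Z_m,W)$ has square zero. Furthermore, the map
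$$
(\gamma+\rho)u\mapsto\big((\gamma+m\rho)u,\ \rho|_P\,u\big),\qquad\gamma\in J,\ \rho\in R,
$$
is an isomorphism of $H^*(W)$-modules from $H^*(U)u$ to this kernel. We conclude that
$$
H^*(Z_m)\cong H^*(W)\oplus H^*(U)u,\qquad u^2=0,
$$
as graded rings. The right-hand side does not depend on $m$.

\medskip
{\bf Homotopy groups of $Z_m$.} Let $S_m\to Z_m$ be the pull-back under $r$ of the circle bundle $S_c(K)\to W$. Let $K_m$ be the push-out of
$$
(K\times\{o\})\cup(K'\times\P^1)\ \supset\ \{v\}\times\P^1\ \xrightarrow{\ g_m\ }\ \P^1 .
$$
The map $\mu\times id$ induces a map $S_m\to K_m$. We claim that it is $5$-connected.

Let $S_P\subset S_U\subset S_c(K)$ be the preimages of $P\subset U\subset W$. Since $c\ge 3$, Proposition \ref{prop:model} shows that $S_c(K)\to K$ and $S_P\to\{v\}$ are $5$-connected. By the same proposition and Lemma \ref{lem:gluing}, so is
$$
S_U=S_3(K')\cup_{S_3(\{v\})}S_P\to K' .
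$$
Applying Lemma \ref{lem:gluing} first to the union which defines $Q$, and then to the push-out \eqref{eq:pushout}, we obtain the claim.

The space $K_m$ is obtained from $K\vee\P^1\simeq S^2\vee S^2$ by attaching the top cell of $K'\times\P^1\cong S^3\times S^2$. Let $\iota_1,\iota_2$ be the generators of $\pi_2(S^2\vee S^2)$ given by the two spheres. The attaching map is the Whitehead product
$$
[\iota_1\circ\eta,\ m\iota_2]=m\theta,\qquad\theta:=[\iota_1\circ\eta,\ \iota_2]\in\pi_4(S^2\vee S^2).
$$
We have $2\theta=\pm[[\iota_1,\iota_1],\iota_2]$. The rational homotopy Lie algebra of $S^2\vee S^2$ is the free graded Lie algebra on $\iota_1,\iota_2$, see \cite{Hilton}, and in it this bracket is nonzero. Thus, $\theta$ has infinite order. Hence, $\theta$ has order $m$ in
$$
\pi_4(K_m)=\pi_4(S^2\vee S^2)/\langle m\theta\rangle .
$$
Since $K_m$ is connected and simply connected, so are $S_m$ and $Z_m$. Moreover, $\pi_4(Z_m)\cong\pi_4(S_m)\cong\pi_4(K_m)$. Proposition \ref{prop:family} follows. \qed

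\medskip
{\em Proof of Theorem \ref{thm:infinite}.} Let $n\ge 2N+1$, where $N$ is as in Proposition \ref{prop:family}. Let $L_m$ be the link of the $n$-dimensional singularity which Theorem \ref{thm:contract} associates with $Z_m\subset\P^N$. It is stably parallelizable. The map $L_m\to Z_m$ is $n$-connected, since $2(n-N)-1\ge n$. In particular, $L_m$ is simply connected and $\pi_4(L_m)$ contains an element of order $m$. These groups are finitely generated, so each isomorphism type of $\pi_4(L_m)$ occurs for only finitely many $m$.

It therefore suffices to show that the rings $H^*(L_m)$ fall into finitely many isomorphism types. By connectivity and Poincar\'e duality,
$$
H^j(L_m)\cong
\begin{cases}
H^j(Z_m), & j<n,\\
H_{2n-1-j}(Z_m), & j\ge n .
\end{cases}
$$
Since $2\dim Z_m<n$, the classes of the first kind form a subring isomorphic to $H^*(Z_m)$. The product of two classes of the second kind vanishes for degree reasons. The product of a class of the first kind with a class of the second kind is, up to a sign depending only on the degrees, the cap product on $Z_m$.

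Identify all the rings $H^*(Z_m)$ with a single ring $H^*$. By the universal coefficient theorem, we can then choose isomorphisms
$$
H_q(Z_m)\cong\operatorname{Hom}(H^q,\Z)\oplus\operatorname{Ext}(H^{q+1},\Z)
$$
whose first component is the evaluation map. The first component of a cap product is determined by the cup product, so it does not depend on $m$. The second component is a bilinear map from a fixed pair of finitely generated groups to a fixed finite group. There are only finitely many such maps. Theorem \ref{thm:infinite} follows. \qed

\section{Constructing singularities and irreducible varieties}\label{sec:constructing}

We now prove Theorem \ref{thm:main}. Replacing $K$ with a homotopy equivalent complex, we assume that it is simplicial. We fix $c:=n+1$, $V:=\C^c$ and
$$
Z:=Z_c(K)\subset\P^N:=\P(V^I) .
$$
By Proposition \ref{prop:model}, the map $Z\to K\times\CPinf$ is $n$-connected. In particular, $Z$ is connected.

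\medskip
{\em Proof of Part 1.} Apply Theorem \ref{thm:contract} to $Z$, in a dimension $m\ge 2N+n$. We obtain an $m$-dimensional isolated singularity whose link is stably parallelizable and admits an $n$-connected map to $Z$, hence to $K\times\CPinf$.

Intersect this singularity with generic hyperplanes through the singular point, one at a time, until its dimension is $n+1$. Each step starts in dimension $\ge n+2$. By Theorem \ref{thm:lefschetz}, the inclusion of the new link in the old one is $n$-connected. The new link is cut out transversally by a single complex-valued function. It therefore has trivial normal bundle in the old link, and is again stably parallelizable. The final link is connected, so normalizing the singularity does not change it. \qed

\medskip
{\em Proof of Part 2.} We will embed an unfolded copy of $Z$ in a projective space and then fold it back.

\medskip
{\bf Unfolding.} Take a spanning tree of $K$. For each maximal simplex $\sigma$ of $K$, attach a new copy of $\sigma$ to this tree at one of the vertices of $\sigma$. We get a contractible complex $\tilde K$, with vertex set $\tilde I$, and a simplicial map $p:\tilde K\to K$. This map is injective on every simplex, and every simplex of $K$ is the image of a simplex of $\tilde K$. Set
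$$
\tilde Z:=Z_c(\tilde K)\subset\P^M:=\P(V^{\tilde I}) .
$$
Note that $M\ge c-1=n$. Consider the linear map
$$
p_*: V^{\tilde I}\to V^I,\qquad (p_*x)_i=\sum_{p(j)=i}x_j .
$$
For every simplex $\sigma$ of $\tilde K$, it maps $V^\sigma$ onto $V^{p(\sigma)}$ by relabeling the coordinates. Thus, it induces surjective maps $S_c(\tilde K)\to S_c(K)$ and $\tilde Z\to Z$, which satisfy $\mu\circ p_*=p\circ\mu$.

\begin{lemma}\label{lem:hat}
The push-out $\hat X:=\P^M\cup_{\tilde Z}Z$ admits an $n$-connected map to $K\times\CPinf$.
\end{lemma}
\begin{proof}
Since $\tilde K$ is contractible, $\mu:\tilde Z\to\tilde K$ extends to a continuous map $\P^M\to\tilde K$. Together with $\mu: Z\to K$, this extension defines a map
$$
\hat X\to\tilde K\cup_{\tilde K}K=K .
$$
The space $\hat S:=S^{2M+1}\cup_{S_c(\tilde K)}S_c(K)$ is a principal circle bundle over $\hat X$. Each of the maps
$$
S^{2M+1}\to\tilde K,\qquad S_c(\tilde K)\to\tilde K,\qquad S_c(K)\to K
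$$
is $n$-connected. By Lemma \ref{lem:gluing}, so is $\hat S\to K$. Now apply Lemma \ref{lem:circle}.
\end{proof}

\medskip
{\bf Dimension reduction.} Let $\tilde B\subset\tilde Z$ and $B\subset Z$ be the sets of points which have at most $n$ nonzero scalar coordinates. These are unions of coordinate subspaces of dimension $n-1$, and $p_*$ maps $\tilde B$ onto $B$.

\begin{lemma}\label{lem:skeleton}
The map $\tilde Z\cup_{\tilde B}B\to Z$ is $n$-connected.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:circle}, we can work with the map of circle bundles
$$
\delta: S_c(\tilde K)\cup_{S_{\tilde B}}S_B\to S_c(K),
$$
where $S_{\tilde B}$ and $S_B$ are the preimages of $\tilde B$ and $B$.

The unit sphere in a complex coordinate space is the join of its coordinate circles. Give each circle the cell structure with the vertex $1$ and a single edge, and give the sphere the cell structure of the join. On each open cell, the number $\ell$ of nonzero coordinates is constant, and the dimension of the cell is $\ge\ell-1$. The sets $S_{\tilde B}\subset S_c(\tilde K)$ and $S_B\subset S_c(K)$ are subcomplexes. The map $p_*$ carries each cell of $S_c(\tilde K)$, together with its characteristic map, to a cell of $S_c(K)$ with the same $\ell$. Every cell of $S_c(K)$ is obtained in this way.

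Thus, the source and the target of $\delta$ are both obtained from $S_B$ by attaching cells of dimension $\ge n$. Let $A'$ and $A$ be the unions of $S_B$ with the $n$-cells of the source and of the target, respectively. The inclusions of $A'$ and $A$ are $n$-connected, so it suffices to consider $\delta: A'\to A$.

The $n$-cells which are attached to $S_B$ in $A'$ are those attached in $A$, with repetitions, and with the same attaching maps. Choosing one copy of each, we get a section $A\to A'$ of $\delta$. The remaining $n$-cells of $A'$ are attached along maps which are null-homotopic in the image of this section. Hence, the section is bijective on $\pi_i$ for $i<n$. It follows that $\delta: A'\to A$ is bijective on $\pi_i$ for $i<n$. It is surjective on $\pi_n$, since it has a section.
\end{proof}

Choose $e$ larger than the degrees of a set of generators of the homogeneous ideal of $\tilde B\subset\P^M$. Let $\Lambda$ be the space of forms of degree $e$ in this ideal. Then $\Lambda$ has no base points outside of $\tilde B$, and it defines an embedding of $\P^M\setminus\tilde B$.

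Let $\tilde X\supset\tilde B$ be the common zero set of $M-n$ generic elements of $\Lambda$. By Bertini's theorem, $\tilde X\setminus\tilde B$ is irreducible of dimension $n$. Every component of $\tilde X$ has dimension $\ge n>\dim\tilde B$. Therefore, $\tilde X$ is irreducible.

Let $\Phi$ be the morphism from $\P^M$ to a projective space whose coordinates are a basis of $\Lambda$, together with all monomials of degree $e$ in the coordinates of $p_*x$. It is defined everywhere, since $p_*x\ne 0$ on $\tilde B$. The coordinates from $\Lambda$ show that $\Phi$ is injective on $\P^M\setminus\tilde B$, and that the image of this set is disjoint from $\Phi(\tilde B)$. On $\tilde B$, the morphism $\Phi$ is the map $\tilde B\to B$ followed by a Veronese embedding. Hence,
$$
X:=\Phi(\tilde X)
$$
is an irreducible projective variety of dimension $n$, homeomorphic to $\tilde X\cup_{\tilde B}B$.

Lastly, consider the maps
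$$
X=\tilde X\cup_{\tilde B}B\ \longrightarrow\ \P^M\cup_{\tilde B}B=\P^M\cup_{\tilde Z}\big(\tilde Z\cup_{\tilde B}B\big)\ \longrightarrow\ \P^M\cup_{\tilde Z}Z=\hat X .
$$
The first map is $n$-connected by Theorem \ref{thm:lefschetz} and Lemma \ref{lem:gluing}. The second map is $n$-connected by Lemmas \ref{lem:skeleton} and \ref{lem:gluing}. Composing them with the map from Lemma \ref{lem:hat}, we obtain an $n$-connected map $X\to K\times\CPinf$. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
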